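\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\mb}{\mathsf{b}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}

\title[The uniform error in stochastic homogenization]{A limit law for the uniform error in stochastic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

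\begin{abstract}
We determine the size and the limiting distribution of the homogenization error, measured in the supremum norm, for parabolic and elliptic equations in divergence form in dimension $d\ge3$. The coefficients are local functions of a Poisson process, with arbitrary ellipticity ratio and no smoothness. For a non-degenerate medium, the error is asymptotic to a constant times $\eps|\log\eps|^{1/d}$, and the constant solves an optimal design problem. The relative fluctuations, multiplied by $d^2|\log\eps|$, converge to the standard Gumbel law.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Let $d\ge3$, and let $a$ be a stationary random field of symmetric, uniformly elliptic matrices with a short range of dependence. We compare the solutions of
\begin{equation}\label{e:eq}
\partial_s u_\eps=\nabla\cdot\big(a(\tfrac x\eps)\nabla u_\eps\big),\qquad
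\partial_s u=\nabla\cdot(\bar a\nabla u),\qquad u_\eps(0,\cdot)=u(0,\cdot)=f
\end{equation}
on $\R_+\times\R^d$, where $\bar a$ is the homogenized matrix. Gu and Mourrat \cite{GM} proved that at a fixed point $(T,x)$,
\begin{equation}\label{e:GM}
u_\eps(T,x)-u(T,x)=\eps\nabla u(T,x)\cdot\phi(x/\eps)+o(\eps)\quad\text{in }L^1(\P),
\end{equation}
where $\phi$ is the stationary corrector. This describes the error at a point chosen before the medium is sampled.

Our aim is to describe the error at the \emph{worst} point. We show that, unless the medium is degenerate,
\begin{equation}\label{e:intro}
\sup_{x\in\R^d}|u_\eps(T,x)-u(T,x)|=\eps\,m_\eps\Big(1+\frac{\mathsf G_\eps}{d^2|\log\eps|}\Big),
\end{equation}
where $\mathsf G_\eps$ converges in law to a standard Gumbel variable, and $m_\eps$ is deterministic with
\[
m_\eps\sim(d\,|\log\eps|)^{1/d}\,\max_x\kappa\big(\nabla u(T,x)\big).
\]
The seminorm $\kappa$ is given by a variational formula. The scale $1/(d^2|\log\eps|)$ of the relative fluctuations depends neither on the medium nor on the data.

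\subsection{Context}

For periodic coefficients the uniform error is of order $\eps$ \cite{AL}. For random coefficients, an algebraic rate goes back to Yurinskii \cite{Yu}, and optimal rates in averaged norms come from the theory begun in \cite{GO11} and \cite{AS}. Under a finite range of dependence, the corrector has Gaussian moments \cite{GO}, and even tails of order $\exp(-ct^{2+\delta})$ for some $\delta>0$ \cite{AKM}. Such bounds control its maximum from above, but they give neither its order nor its law.

The limit theorems of the field concern spatial averages. The averages of $\phi$ converge to a variant of the Gaussian free field \cite{MN,AKM}, and those of $u_\eps$ are asymptotically Gaussian \cite{GM2,DGO}. The maximum of the discrete free field in $d\ge3$ is of order $(\log\text{volume})^{1/2}$ and has Gumbel fluctuations \cite{CCH}. One might therefore expect an error of order $\eps|\log\eps|^{1/2}$.

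By \eqref{e:intro}, this prediction is false. The largest error comes from a region of diameter about $\eps|\log\eps|^{1/d}$ in which the medium happens to homogenize to the wrong, position-dependent, matrix. This is a nonlinear large deviation. To obtain a limit law we must know how its probability varies, up to a factor $1+o(1)$. Logarithmic asymptotics do not suffice, and no explicit formula or Gaussian comparison is available. We know of no earlier limit law for the uniform error in dimension $d\ge3$.

\subsection{The approach}

We first make \eqref{e:GM} uniform in $x$, with an algebraic rate. The problem then concerns the extremes of $\phi$, and has three parts.

The first is to show that a value of size $t$ is created within distance $O(t)$. This needs Gaussian concentration at exactly the central limit scale. We obtain it from Talagrand's inequality \cite{Ta}, using that the energy is both convex in $a$ and concave in $a^{-1}$.

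The second is the asymptotics $\P(\xi\cdot\phi(0)>t)=\exp(-(t/\kappa(\xi))^d+o(t^d))$. It follows from a large deviation principle in the topology of $G$-convergence.

The third, and main, part is a ratio limit theorem. We find a local pattern whose insertion at distance about $Kt$, with $K$ large, shifts the corrector near the origin by a predictable amount on average. Inserting and removing patterns compares the probabilities of nearby levels, at a price that depends only on the number of patterns present. Moving $\tau t^d$ patterns and comparing with the logarithmic asymptotics determines this price. Moving a bounded number of patterns then gives the ratio limit.

\subsection{Other relevant work}

Deducing ratio limits from exchanges of local patterns is an idea of Kesten \cite{Ke}, who used it for self-avoiding walks. That extremes come from atypical windows of logarithmic volume is the principle behind the Erd\H os--R\'enyi law \cite{ER}. It was applied heuristically to currents in resistor networks in \cite{MG}. Large deviations for homogenization in dimension one are studied in \cite{BGL}. We use the topology of \cite{DM} and the subadditive quantities of \cite{AS,AKM}. The restriction of a convex function to its typical tangent planes, used in Lemma~\ref{l:conc}, is a known device in convex concentration, see \cite{AdS}.

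Another continuation of \cite{GM} concerns the bias $\E[u_\eps]-u$ to high order \cite{Bo,KL,Du,BS}. We do not address it here.

\subsection{Organization and notation}

Section~\ref{s:main} states the results. Section~\ref{s:cor} localizes the corrector, and Section~\ref{s:rem} proves the uniform expansion. Sections~\ref{s:ld}--\ref{s:ratio} study the tail of the corrector. The proofs are completed in Sections~\ref{s:max} and~\ref{s:ell}.

We write $B_r$ for the ball of radius $r$, $Q_r=[-r/2,r/2]^d$, $\la x\ra=(1+|x|^2)^{1/2}$ and $\la f,g\ra=\int fg$. Repeated indices are summed. For a field $h$ we set $h^\eps=h(\cdot/\eps)$, and we set $a_t=a(t\,\cdot)$. The operator $L_A=-\nabla\cdot A\nabla$ has an inverse with values in $\dot H^1(\R^d)\subset L^{2d/(d-2)}$, and a Green function $G_A$. We abbreviate $L_\eps=L_{a^\eps}$, $\bar L=L_{\bar a}$ and $\bar G=G_{\bar a}$.

The letter $Z$ denotes a nonnegative random variable with $\E[e^{Z^2}]\le2$. This property is preserved by convex combinations. The letter $Y$ denotes a random variable each of whose moments is bounded uniformly in $\eps$. Like the constants $c$ and $C$, both may change from line to line.

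We use freely the Caccioppoli and Meyers inequalities, the De Giorgi--Nash estimates (with exponent $\alpha$), and the bound $G_A(x,y)\le C|x-y|^{2-d}$. For $G$-convergence we refer to \cite{JKO}.

\section{Assumptions and main results}\label{s:main}

As in \cite{GM}, let $\omega$ be a Poisson point process on $\mathcal M\times\R^d$ with intensity $\mu\otimes dx$, where $\mu$ is a $\sigma$-finite measure on a Polish space $\mathcal M$. Let $\mathcal S$ be the set of symmetric matrices $\mb$ with $I\le\mb\le\Lambda I$. We assume that $a(x)=\mathbf a(\omega-x)$, where $\mathbf a$ is measurable, takes values in $\mathcal S$, and depends only on the points lying in $\mathcal M\times B_1$.

Let $\cA$ be the set of measurable maps $\R^d\to\mathcal S$. It is compact and metrizable for $G$-convergence. Let $\cA_0$ be the subset of fields equal to $\bar a$ outside a bounded set. For $A\in\cA$, a cube $Q$ and $\mb\in\mathcal S$, define
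\[
\cD(A,Q,\mb)=\sum_{i=1}^d\min_{v,j}\fint_Q(j-A\nabla v)\cdot A^{-1}(j-A\nabla v).
\]
The minimum is over $v\in x_i+H^1_0(Q)$ and over $j\in L^2(Q)^d$ such that $(j-\mb e_i)1_Q$ is divergence-free in $\R^d$. This quantity is small when $A$ behaves in $Q$ like the constant $\mb$. The cost per unit volume of such behavior is
\begin{equation}\label{e:J}
J(\mb)=\sup_{\delta>0}\,\liminf_{t\to\infty}\,-t^{-d}\log\P\big(\cD(a,Q_t,\mb)<\delta\big),
\end{equation}
and we set $\cJ(A)=\int_{\R^d}J(A(x))\,dx$.

The corrector of a field $A\in\cA_0$ is the continuous map $\Phi[A]:\R^d\to\R^d$ with components $\Phi_i[A]=L_A^{-1}\nabla\cdot((A-\bar a)e_i)$. We define
\begin{equation}\label{e:kappa}
\kappa(\xi)=\sup\big\{\xi\cdot\Phi[A](0)\ :\ A\in\cA_0,\ \cJ(A)\le1\big\}.
\end{equation}
We call the medium \emph{non-degenerate} if $J(\mb)<\infty$ for some $\mb\ne\bar a$.

\begin{thm}\label{t:main}
Let $d\ge3$, $T>0$ and $f\in C_c^\infty(\R^d)\setminus\{0\}$. Set
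\[
\mathcal E_\eps=\|u_\eps(T,\cdot)-u(T,\cdot)\|_{L^\infty(\R^d)},\qquad\kappa_*=\max_x\kappa(\nabla u(T,x)).
\]
If the medium is non-degenerate, then $0<\kappa_*<\infty$, and there are deterministic numbers $m_\eps\sim\kappa_*(d|\log\eps|)^{1/d}$ such that for every $y\in\R$,
\begin{equation}\label{e:main}
\lim_{\eps\to0}\P\Big(d^2|\log\eps|\Big(\frac{\mathcal E_\eps}{\eps m_\eps}-1\Big)\le y\Big)=\exp(-e^{-y}).
\end{equation}
Otherwise $\kappa=0$, and $\mathcal E_\eps=o(\eps|\log\eps|^{1/d})$ in probability.
\end{thm}

The theorem rests on the following description of the tail of the corrector.

\begin{thm}\label{t:tail}
The function $\kappa$ is a seminorm. It vanishes at $\xi$ if and only if $\mb\xi=\bar a\xi$ for every $\mb$ with $J(\mb)<\infty$. Moreover,
\[
\lim_{t\to\infty}t^{-d}\log\P(\xi\cdot\phi(0)>t)=-\kappa(\xi)^{-d}.
\]
If $\kappa(\xi)>0$, then conditionally on $\xi\cdot\phi(0)>t$, the variable $d\,\kappa(\xi)^{-d}t^{d-1}(\xi\cdot\phi(0)-t)$ converges in law to a standard exponential variable as $t\to\infty$.
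\end{thm}

\begin{thm}\label{t:ell}
Theorem~\ref{t:main} also holds with $u_\eps(T,\cdot)$ and $u(T,\cdot)$ replaced by the solutions in $H^1(\R^d)$ of $U_\eps+L_\eps U_\eps=f$ and $U+\bar LU=f$.
\end{thm}

\begin{rem}
If $\mu$ is finite, emptying a cube shows that $J(\mathbf a(\emptyset))\le\mu(\mathcal M)$. The medium is then non-degenerate as soon as $\mathbf a(\emptyset)\ne\bar a$. This covers, for instance, Poisson inclusions of one scalar conductivity in a background of another.
\end{rem}

\begin{rem}
The number $m_\eps$ is defined as a quantile, and we identify only its leading order. The proof uses that the equation is scalar and that $a$ is symmetric. It does not treat boundaries.
\end{rem}

\section{Localization of the corrector}\label{s:cor}

From quantitative homogenization we take only the following. Part (i) is \cite[Corollary~2]{GO} and the discussion around it. Part (ii) is the large-scale Lipschitz estimate of \cite{AS}, see also \cite[Proposition~3.1]{AKM}.

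\begin{thm}\label{t:input}
\emph{(i)} There are stationary, centered fields $\phi_i$ and $\sigma_{ijk}=-\sigma_{ikj}$, with square integrable gradients, such that $V_i=x_i+\phi_i$ solves $L_aV_i=0$ and $q_i=a\nabla V_i-\bar ae_i$ satisfies
\[
q_{ij}=\partial_k\sigma_{ijk},\qquad-\Delta\sigma_{ijk}=\partial_jq_{ik}-\partial_kq_{ij}.
\]
All moments of $\|(\phi,\sigma)\|_{L^2(B_1)}$ are finite.

\emph{(ii)} There is a random variable $\mathcal X$ with finite moments of all orders such that, if $R\ge4\sqrt d$ and $L_av=0$ in $B_R$, then $\|\nabla v\|_{L^2(B_{2\sqrt d})}\le\mathcal XR^{-1}\sup_{B_R}|v|$.
\end{thm}

By local regularity, $\sup_{B_1}|\phi|$ and $\|\nabla\phi\|_{L^2(B_1)}$ have all moments. So does $\sup_{B_1}|\sigma|$. Indeed, for $x\in B_1$ we have $|\sigma(x)|\le C\|\sigma\|_{L^2(B_3)}+C\int_{B_3}|q(y)||x-y|^{1-d}dy$, and $\fint_{B_s(x)}|\nabla V|\le Cs^{\alpha-1}\sup_{B_4}|V|$ for $s\le1$.

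With $\Gamma_i=\phi_ia-\sigma_i$, every smooth $u$ satisfies the usual identity
\begin{equation}\label{e:2s}
L_\eps(u+\eps\phi_i^\eps\partial_iu)=\bar Lu-\eps\nabla\cdot(\Gamma_i^\eps\nabla\partial_iu).
\end{equation}
By stationarity $\E[\partial_l\phi_k\,\sigma_{ilj}]=\E[\phi_kq_{ij}]$, so that $\E[\nabla V_k\cdot\Gamma_ie_j]=\E[\phi_iq_{kj}-\phi_kq_{ij}]$. This is antisymmetric in $(i,k)$, while $\int\partial_{ij}u\,\partial_kv$ is symmetric in $(i,k)$. Hence, for smooth decaying $u$ and $v$,
\begin{equation}\label{e:cancel}
\E\int(\nabla V_k\cdot\Gamma_ie_j)^\eps\,\partial_{ij}u\,\partial_kv=0.
\end{equation}
This is a form of the cancellation found in \cite{GM}, see also \cite{BFFO}.

We use Talagrand's inequality \cite{Ta} in the following form. Let $F$ be a bounded function of independent variables $(\omega_z)$. Suppose that for each $\omega$ there are weights with $\sum_zc_z(\omega)^2\le s^2$ and
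\begin{equation}\label{e:tal}
F(\omega)\le F(\omega')+\sum_zc_z(\omega)1_{\omega_z\ne\omega'_z}\quad\text{for all }\omega'.
\end{equation}
Then $F$ deviates from a median by more than $x$ with probability at most $4e^{-x^2/(4s^2)}$. The case of countably many variables follows by conditioning on finitely many, which preserves \eqref{e:tal}.

\begin{lem}\label{l:conc}
For $f,g\in C_c^\infty(B_4)$ and $\eps\le1$,
\[
\big|\la g,(L_\eps^{-1}-\bar L^{-1})f\ra\big|\le C\|f\|_{C^1}\|g\|_{C^1}\big(\eps^2+\eps^{d/2}Z\big).
\]
\end{lem}

\begin{proof}
By polarization we may take $g=f$ and $\|f\|_{C^1}\le1$. In this proof, let $u_\eps=L_\eps^{-1}f$ and $u=\bar L^{-1}f$. Then $|\nabla^nu|\le C\la x\ra^{2-d-n}$ for $n\le2$.

We begin with the mean. By \eqref{e:2s}, $w=u_\eps-u-\eps\phi_i^\eps\partial_iu$ solves $L_\eps w=\eps\nabla\cdot(\Gamma_i^\eps\nabla\partial_iu)$. The energy estimate gives
\begin{equation}\label{e:H1}
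\|\nabla u_\eps-(\nabla V_k)^\eps\partial_ku\|_{L^2}\le\eps Y.
\end{equation}
Since $\la f,w\ra=-\eps\int\nabla u_\eps\cdot\Gamma_i^\eps\nabla\partial_iu$, we deduce from \eqref{e:cancel} and $\E\phi=0$ that $|\E\la f,u_\eps-u\ra|\le C\eps^2$.

We turn to the fluctuations of $F=\la f,u_\eps\ra$. Let $\omega_z$ be the restriction of $\omega$ to $z+[0,1)^d$, for $z\in\Z^d$. It affects $a^\eps$ only in $O_z=\eps(z+(-1,2)^d)$. Put
\[
S(h)^2=\sum_z\Big(\int_{O_z}|h|^2\Big)^2.
\]
Theorem~\ref{t:input}(ii), applied to the Green function, shows that
\[
\Big(\fint_{O_z}|\nabla G_{a^\eps}(\cdot,y)|^2\Big)^{1/2}\le C\mathcal X_z|\eps z-y|^{1-d}\quad\text{if }|\eps z-y|\ge C\eps,
\]
where $\mathcal X_z$ is a translate of $\mathcal X$. We integrate this against $|f|$, and use the energy estimate for the part of $f$ in $B_{C\eps}(\eps z)$. This gives $(\fint_{O_z}|\nabla u_\eps|^2)^{1/2}\le C(1+\mathcal X_z)\la\eps z\ra^{1-d}$, and hence $\E[S(\nabla u_\eps)^2]\le C\eps^d$. So for $s=C\eps^{d/2}$, the event that $S(\nabla u_\eps)\le s$ and $S(a^\eps\nabla u_\eps)\le s$ has probability at least $1/2$.

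Now
\[
F=\max_{v\in\dot H^1}\Big(2\la f,v\ra-\int\nabla v\cdot a^\eps\nabla v\Big)=\min_{-\nabla\cdot j=f}\int j\cdot(a^\eps)^{-1}j.
\]
Let $F_-$ be the maximum restricted to $S(\nabla v)\le s$, and $F_+$ the minimum restricted to $S(j)\le s$. The constraint sets are deterministic, closed, convex and nonempty. We have $F_-\le F\le F_+$, with equalities on the event above. Using the optimizer for $\omega$ as a competitor for $\omega'$, we see that $F_-$ and $-F_+$ satisfy \eqref{e:tal} with $\Lambda s$ in place of $s$. Thus each of $F_\pm$ lies within $CsZ$ of its median. Since $F_-=F_+$ with probability at least $1/2$, the medians differ by at most $Cs$. Therefore $|F-\E F|\le CsZ$.
\end{proof}

Fix $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. For $r>0$ and $A\in\cA$, define the vector-valued functions
\[
h_r=\bar L\big(\chi(x/r)x\big),\qquad\Phi_r[A]=(L_A^{-1}-\bar L^{-1})h_r.
\]
Then $x+\Phi_r[A]$ is $A$-harmonic in $B_r$, and $\Phi_{Kt}[a]=t\,\Phi_K[a_t](\cdot/t)$. If $A=\bar a$ outside $B_r$, then $\Phi_r[A]=\Phi[A]$. By the De Giorgi--Nash estimate, $A\mapsto\Phi_r[A]$ is continuous for locally uniform convergence. The bound on $G_A$ and the maximum principle in $B_R$ give
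\begin{equation}\label{e:det}
|\Phi_r[A]|\le Cr,\qquad|\Phi_r[A]-\Phi_r[A']|\le Cr(r/R)^{d-2}\ \text{ if $A=A'$ on $B_R$, $R\ge4r$}.
\end{equation}

\begin{prop}\label{p:loc}
For $r\ge1$ we have $\sup_{B_{r/2}}|\phi-\Phi_r[a]|\le C(r^{-1}+r^{1-d/2}Z)$. In particular,
\begin{equation}\label{e:loc}
\P\Big(\sup_{B_{r/2}}|\phi-\Phi_r[a]|>s\Big)\le2\exp(-cs^2r^{d-2})\quad\text{for }s\ge C/r.
\end{equation}
\end{prop}

\begin{proof}
Take $\zeta\in C_c^\infty(B_1)$ equal to $1$ on $B_{3/4}$, and set
\[
[W]=\sum_{n\in\Z^d}\la n\ra^{-d-2}|\la\zeta e^{in\cdot x},W\ra|.
\]
We claim that if $W$ is $A$-harmonic in $B_1$ for some $A\in\cA$, then
\begin{equation}\label{e:weak}
\sup_{B_{1/2}}|W|\le C[W].
\end{equation}
Let $\frac12\le s<s'\le\frac34$ and mollify $W$ at scale $c(s'-s)$. On $B_s$, the result is bounded by $C(s'-s)^{-d-2}[W]$, by Fourier series. By H\"older regularity, it differs from $W$ by at most $\frac12\sup_{B_{s'}}|W|$ if $c$ is small. The standard iteration in $s$ gives \eqref{e:weak}.

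The function $W=(\Phi_{2r}[a]-\Phi_r[a])(r\,\cdot)$ is $a_r$-harmonic in $B_1$. It equals $r(L_\eps^{-1}-\bar L^{-1})(h_2-h_1)$ with $\eps=1/r$. By \eqref{e:weak} and Lemma~\ref{l:conc},
\[
\sup_{B_{r/2}}|\Phi_{2r}[a]-\Phi_r[a]|\le C(r^{-1}+r^{1-d/2}Z).
\]
These bounds are summable over dyadic scales, so it remains to identify the limit. Apply \eqref{e:weak} to $(\Phi_r[a]-\phi)(r\,\cdot)$. As $r\to\infty$, $[\Phi_r[a](r\,\cdot)]\to0$ in $L^1(\P)$ by Lemma~\ref{l:conc}, and $[\phi(r\,\cdot)]\to0$ in $L^1(\P)$ by the ergodic theorem.
\end{proof}

We record three consequences. First, taking $r=cs$ in \eqref{e:det} and \eqref{e:loc} gives
\begin{equation}\label{e:crude}
\P\big(\sup\nolimits_{B_1}|\phi|>s\big)\le C\exp(-cs^d).
\end{equation}

Second, let $\phi^{r,R}=\Phi_r[a1_{B_R}+\bar a1_{B_R^c}]$. It depends only on the points in $B_{R+1}$, and \eqref{e:det} and \eqref{e:loc} control its distance to $\phi$ on $B_{r/2}$. We also use its translates. Since $\|\phi(0)-\phi^{r,r^3}(0)\|_{L^2(\P)}\le Cr^{-1/2}$ for $r\ge2$, we obtain
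\begin{equation}\label{e:cov}
|\E[\phi_i(0)\phi_j(x)]|\le C\la x\ra^{-1/6}.
\end{equation}

Third, we may and do define $\phi$ as the locally uniform limit of $\Phi_{2^n}[a]$, for every field for which this limit exists. If it exists for $a$, and $a'=a$ outside a bounded set, then it exists for $a'$, and
\begin{equation}\label{e:pert}
\phi_i'-\phi_i=L_{a'}^{-1}\nabla\cdot\big((a'-a)\nabla V_i\big)=L_a^{-1}\nabla\cdot\big((a'-a)\nabla V_i'\big).
\end{equation}
To see this, write the same identity for $L_a^{-1}h_{2^n}$ and $L_{a'}^{-1}h_{2^n}$ and pass to the limit. For harmonic functions, convergence in $H^1_{\rm loc}$ and locally uniform convergence are equivalent.

\section{A uniform bound on the remainder}\label{s:rem}

We return to the solutions of \eqref{e:eq}, and set $w=u_\eps-u-\eps\phi_i^\eps\partial_iu$.

\begin{prop}\label{p:unif}
There is $\alpha_0>0$ such that $\E\|w(T,\cdot)\|_{L^\infty(\R^d)}\le C\eps^{1+\alpha_0}$.
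\end{prop}

\begin{proof}
By \eqref{e:2s},
\[
(\partial_s+L_\eps)w=\eps\nabla\cdot(\Gamma_i^\eps\nabla\partial_iu)-\eps\phi_i^\eps\partial_s\partial_iu,\qquad w(0)=-\eps\phi^\eps\cdot\nabla f.
\]
The function $u$ is a Schwartz function, uniformly on $[0,T]$. So the data, multiplied by $\la x\ra$, are bounded by $\eps Y$ in $L^p$ for each finite $p\ge2$. The weighted energy estimate gives
\begin{equation}\label{e:en}
\sup_{s\le T}\|\la x\ra w(s)\|_{L^2}+\|\nabla w\|_{L^2((0,T)\times\R^d)}\le\eps Y.
\end{equation}
The interior H\"older estimate with data in $L^p$, $p>d+2$ \cite[Chapter~III]{LSU}, then gives $\|w(T)\|_{C^\alpha(B_1(x))}\le\eps Y/\la x\ra$ for all $x$. Let $\psi_\delta$ be a mollifier at a small scale $\delta$. It follows that
\begin{equation}\label{e:net}
\|w(T)\|_{L^\infty}\le\eps\delta^\alpha Y+\sum_{y\in\delta\Z^d\cap B_{1/\delta}}|\la\psi_\delta(\cdot-y),w(T)\ra|.
\end{equation}
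Fix $g=\psi_\delta(\cdot-y)$. In the rest of the proof, $O(\cdot)$ hides a fixed power of $1/\delta$.

Let $v_\eps$ and $v$ solve the backward heterogeneous and homogenized equations with value $g$ at time $T$. By duality,
\[
\la g,w(T)\ra=-\eps\la v_\eps(0),\phi^\eps\cdot\nabla f\ra-\eps\int_0^T\!\!\int\big(\nabla v_\eps\cdot\Gamma_i^\eps\nabla\partial_iu+v_\eps\phi_i^\eps\partial_s\partial_iu\big).
\]
The analogue of \eqref{e:en} for $v_\eps$ lets us replace $v_\eps$ by $v$, and $\nabla v_\eps$ by $(\nabla V_k)^\eps\partial_kv$, at a cost $O(\eps^2)$ in $L^1(\P)$. What remains has mean zero, by \eqref{e:cancel}. Thus $\E\la g,w(T)\ra=O(\eps^2)$.

Resampling $\omega_z$ changes $\la g,u_\eps(T)\ra$ by at most $\Lambda\int_0^T\int_{O_z}|\nabla v_\eps||\nabla u_\eps'|$, where $u'_\eps$ is the solution after resampling. By the Efron--Stein inequality,
\[
\operatorname{Var}\la g,u_\eps(T)\ra\le C\sum_z\E\Big[\Big(\int_0^T\!\!\int_{O_z}|\nabla u_\eps|^2+|\nabla v_\eps|^2\Big)^2\Big]=O(\eps^d+\eps^4).
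\]
Here $\eps^d$ is the contribution of $(\nabla V_k)^\eps\partial_ku$ and $(\nabla V_k)^\eps\partial_kv$. The remaining parts of the gradients contribute at most the fourth power of their $L^2$ norms. Finally, $\operatorname{Var}\la g,\eps\phi^\eps\cdot\nabla u(T)\ra=O(\eps^{2+1/6})$ by \eqref{e:cov}.

Therefore $\E|\la g,w(T)\ra|=O(\eps^{13/12})$. We conclude by taking $\delta$ to be a small power of $\eps$ in \eqref{e:net}.
\end{proof}

\section{An analysis of large deviations}\label{s:ld}

Expanding the square in the definition of $\cD$ gives
\[
\cD(A,Q,\mb)=\tr\big(A_{\rm D}+\mb A_{\rm N}^{-1}\mb-2\mb\big),
\]
where $A_{\rm D}$ and $A_{\rm N}$ are the Dirichlet and Neumann effective matrices of $A$ in $Q$. They are continuous for $G$-convergence, and lie between the harmonic and arithmetic means of $A$ over $Q$. We shall use three properties.
\begin{itemize}
\item[(D1)] $\cD$ is continuous in $A$ and uniformly Lipschitz in $\mb$.
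\item[(D2)] For disjoint cubes $Q_{(i)}\subset Q$, gluing competitors gives
\[
|Q|\cD(A,Q,\mb)\le\sum_i|Q_{(i)}|\cD(A,Q_{(i)},\mb)+C\Big|Q\setminus\bigcup_iQ_{(i)}\Big|.
\]
\item[(D3)] If $Q$ shrinks nicely to a Lebesgue point $x$ of $A$, then $\cD(A,Q,\mb)$ converges to $|A(x)^{-1/2}(A(x)-\mb)|^2$.
\end{itemize}

\begin{prop}\label{p:ldp}
For $F\subset\cA$ closed and $O\subset\cA$ open,
\[
\limsup_{t\to\infty}\frac{\log\P(a_t\in F)}{t^d}\le-\inf_F\cJ,\qquad\liminf_{t\to\infty}\frac{\log\P(a_t\in O)}{t^d}\ge-\inf_O\cJ.
\]
\end{prop}

\begin{proof}
Let $J_\delta^-(\mb)$ be the lower limit in \eqref{e:J}, and $J_\delta^+(\mb)$ the corresponding upper limit. Pack $Q_t$ with translates of a large fixed cube $Q_s$, at mutual distance $3$. By independence and (D2), $J^+_{2\delta}(\mb)\le-s^{-d}\log\P(\cD(a,Q_s,\mb)<\delta)$. Hence $J_{2\delta}^+\le J_\delta^-$, and $J=\sup_\delta J_\delta^+$. Qualitative homogenization gives $J(\bar a)=0$, and $J$ is lower semicontinuous by (D1).

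For a dyadic cube $Q$ of side $h$, let $Q'$ be the concentric cube of side $h(1-h)$. For large $t$, the restrictions of $a_t$ to these smaller cubes are independent.

\emph{Upper bound.} By compactness, it suffices to show that if $\cJ(A)>c$, then $A$ has a neighborhood of probability at most $e^{-ct^d}$ for large $t$. Choose $\delta$ and an integer $n$ with $\int_{Q_{2n}}J_{2\delta}^-(A)>c$. Let $\mb_Q=\fint_QA$, and let $\cQ_h$ be the family of dyadic cubes $Q\subset Q_{2n}$ of side $h$ such that $\cD(A,Q',\mb_Q)<\delta$. These inequalities define a neighborhood of $A$, whose probability decays with exponent at least
\[
\sum_{Q\in\cQ_h}|Q'|\,J_\delta^-(\mb_Q).
\]
For almost every $x$ and all small $h$, the cube $Q\ni x$ belongs to $\cQ_h$ and satisfies $J_\delta^-(\mb_Q)\ge J_{2\delta}^-(A(x))$, by (D1) and (D3). By Fatou's lemma, the sum exceeds $c$ for small $h$.

\emph{Lower bound.} Let $A\in O$ with $\cJ(A)<\infty$. Convergence in $L^1_{\rm loc}$ implies $G$-convergence, so we may replace $A$ by $\bar a$ outside a large cube. Next, replace $A$ on each small dyadic cube by its value at a uniformly chosen point. This approximates both $A$ and $J(A)$ in $L^1$. We may thus assume that $A\in\cA_0$ is constant on the cubes of a dyadic grid.

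Let $O_h$ be the set of $A'$ such that $\cD(A',Q',A|_Q)<h$ for every dyadic $Q\subset Q_{1/h}$ of side $h$. By (D1) and (D2), any limit point $A'$ of elements of $O_h$, as $h\to0$, satisfies $\cD(A',Q,A|_Q)=0$ for all small dyadic $Q$. By (D3), $A'=A$. Hence $O_h\subset O$ for small $h$. The probability of $O_h$ decays with exponent at most $\sum_Q|Q|J_h^+(A|_Q)\le\cJ(A)$.
\end{proof}

\begin{lem}\label{l:kappa}
The function $\kappa$ is a seminorm, with the kernel described in Theorem~\ref{t:tail}. If $A\in\cA$, $\cJ(A)<\infty$ and $K\ge1$, then
\begin{equation}\label{e:PhiK}
\sup_{B_{K/2}}\xi\cdot\Phi_K[A]\le\kappa(\xi)\cJ(A)^{1/d}+C|\xi|K^{1-d/2}\cJ(A)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $A\in\cA_0$, and choose $K'\ge K$ with $\Phi[A]=\Phi_{K'}[A]$. The set of $A'$ such that $\sup_{B_{K/2}}|\Phi_{K'}[A']-\Phi_K[A']|>s$ is open. By \eqref{e:loc}, it contains $a_t$ with probability at most $4\exp(-cs^2K^{d-2}t^d)$ for large $t$. The lower bound in Proposition~\ref{p:ldp} therefore gives
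\begin{equation}\label{e:far}
\sup_{B_{K/2}}|\Phi[A]-\Phi_K[A]|\le CK^{1-d/2}\cJ(A)^{1/2}.
\end{equation}
With $K=1$ and \eqref{e:det}, this shows that $\kappa$ is finite. It is sublinear by definition. It is even because $A\mapsto A(-\,\cdot)$ preserves $\cJ$ and changes the sign of $\Phi[A](0)$.

Dilating $A$ by a factor $\lambda$ multiplies $\Phi[A](0)$ by $\lambda$ and $\cJ(A)$ by $\lambda^d$. Using translations as well, we get $\sup\xi\cdot\Phi[A]\le\kappa(\xi)\cJ(A)^{1/d}$. Together with \eqref{e:far}, this proves \eqref{e:PhiK} on $\cA_0$. The general case follows by truncation.

If $\mb\xi=\bar a\xi$ whenever $J(\mb)<\infty$, then $\xi\cdot\Phi[A]=0$ for every $A$ in \eqref{e:kappa}. Otherwise, choose $\mb$ with $J(\mb)<\infty$ and $\mb\xi\ne\bar a\xi$, and set
\begin{equation}\label{e:Astar}
A_*=\bar a+(\mb-\bar a)1_{B_{1/4}}.
\end{equation}
Then $\xi\cdot\Phi[A_*]$ is not identically zero, so $\kappa(\xi)>0$.
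\end{proof}

\begin{prop}\label{p:log}
Let $R\ge0$, $\xi_t\to\xi$ and $s_t/t\to s>0$ as $t\to\infty$. Then
\[
t^{-d}\log\P\Big(\sup_{Q_{Rt}}\xi_t\cdot\phi>s_t\Big)\longrightarrow-(s/\kappa(\xi))^d.
\]
\end{prop}

\begin{proof}
Fix $\delta>0$ and a large $K$. By \eqref{e:det} and \eqref{e:loc}, outside an event of probability $2\exp(-c\delta^2K^{d-2}t^d)$,
\[
\Big|t^{-1}\sup_{Q_{Rt}}\xi_t\cdot\phi-\sup_{Q_R}\xi\cdot\Phi_K[a_t]\Big|\le\delta.
\]
For the upper bound, apply Proposition~\ref{p:ldp} to the closed set $\{\sup_{Q_R}\xi\cdot\Phi_K\ge s-2\delta\}$. Use \eqref{e:PhiK}, then let $K\to\infty$ and $\delta\to0$.

For the lower bound we may assume $\kappa(\xi)>0$. By dilation there is $A\in\cA_0$ with $\xi\cdot\Phi[A](0)>s+2\delta$ and $\cJ(A)\le((s+3\delta)/\kappa(\xi))^d$. For large $K$ it lies in the open set $\{\xi\cdot\Phi_K(0)>s+2\delta\}$, and Proposition~\ref{p:ldp} applies again.
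\end{proof}

\section{An analysis of local switches}\label{s:switch}

Throughout this section we fix $\xi$ with $\kappa(\xi)>0$. If $a'=a$ outside a bounded set $U$, define the symmetric bilinear form
\[
\sT(F,F')=\int F'\cdot(a'-a)\big(F+\nabla L_{a'}^{-1}\nabla\cdot((a'-a)F)\big).
\]
It satisfies $|\sT(F,F')|\le C\|F\|_{L^2(U)}\|F'\|_{L^2(U)}$. By \eqref{e:pert},
\begin{equation}\label{e:infl}
\phi_i'(x)-\phi_i(x)=-\sT(\nabla V_i,\nabla G_a(x,\cdot))\quad\text{for }x\notin\overline U.
\end{equation}
The polarization matrix
\[
\Pi_{ij}(a,a')=\sT(\nabla V_i,\nabla V_j)=\int\nabla V_j\cdot(a'-a)\nabla V'_i
\]
is symmetric, and $\Pi(a',a)=-\Pi(a,a')$. We first find a pattern whose mean polarization does not vanish.

\begin{lem}\label{l:pattern}
There are $\ell>2$ and a set $E$ of configurations in $Q_\ell$, of probability $p\in(0,1)$, with the following property. Let $\omega$ and $\omega'$ be equal and Poisson outside $Q_\ell$. Inside $Q_\ell$, let them be sampled independently, conditionally on $E^c$ and on $E$ respectively. Then $\bar\Pi=\E[\Pi(a,a')]$ satisfies $\bar\Pi\xi\ne0$.
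\end{lem}

\begin{proof}
Let $A_*$ be as in \eqref{e:Astar}. By Proposition~\ref{p:ldp}, there is $\eta_\ell\to0$ such that $\{\operatorname{dist}(a_\ell,A_*)<\eta_\ell\}$ has positive probability. Let $E_\ell$ be the set of configurations in $Q_\ell$ given which this event has positive conditional probability. Then $\P(E_\ell)>0$.

The configuration in $Q_\ell$ determines the coefficients in $Q_{\ell-2}$. Since $G$-convergence is local, qualitative homogenization implies that $\P(E_\ell)\to0$. For the same reason, the pair built from $E_\ell$ satisfies $a_\ell\to\bar a$ and $a'_\ell\to A_*$ in probability.

Along subsequences, almost surely, $\ell^{-1}V(\ell\,\cdot)\rightharpoonup x$ in $H^1_{\rm loc}$, and $\ell^{-1}(V'-V)(\ell\,\cdot)$ is bounded in $\dot H^1$ by \eqref{e:pert}. Every weak limit of $\ell^{-1}V'(\ell\,\cdot)$ is $A_*$-harmonic, so it equals $x+\Phi[A_*]$. The div-curl lemma, applied to $\nabla V_j\cdot a'\nabla V_i'$ and to $a\nabla V_j\cdot\nabla V'_i$, gives
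\[
\ell^{-d}\Pi(a,a')\xi\longrightarrow\int_{B_{1/4}}(\mb-\bar a)(\xi+\nabla\Psi),\qquad\Psi=\xi\cdot\Phi[A_*].
\]
The expectations converge as well, because $\ell^{-d}|\Pi|\le C\fint_{Q_{2\ell}}|\nabla V|^2$ is bounded in $L^2$.

The field $\nabla\Psi$ is constant inside an ellipsoidal inclusion \cite{Mi}. If the limit vanished, then $(A_*-\bar a)(\xi+\nabla\Psi)$ would vanish identically. This would give $\bar L\Psi=0$, hence $\Psi=0$ and $(\mb-\bar a)\xi=0$, a contradiction. Any large $\ell$ is therefore suitable.
\end{proof}

Fix $\ell$ and $E$. Since $\nabla\bar G(y)$ is a negative multiple of $\bar a^{-1}y$, we can fix a closed ball $D\subset B_2\setminus\overline B_1$ such that
\[
\gamma=-\bar\Pi\fint_D\nabla\bar G\quad\text{satisfies}\quad\gamma\cdot\xi>0.
\]
Constants may now depend on $\ell$, $E$ and $D$.

Divide $\R^d$ into the cells $\ell z+Q_\ell$, $z\in\Z^d$. A cell is \emph{on} if its translated configuration belongs to $E$, and \emph{off} otherwise. Given $r$, a cell is \emph{active} if its center lies in $rD$. Let $n\sim|D|(r/\ell)^d$ be the number of active cells. Let $N$ be the number of those that are on, so that $N$ is binomial with parameters $(n,p)$.

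An \emph{up-move} picks uniformly an active cell that is off, and resamples it conditionally on being on. A \emph{down-move} does the reverse. Let $\omega^k$ be the result of $k$ up-moves if $k>0$, and of $|k|$ down-moves if $k<0$. By exchangeability,
\begin{equation}\label{e:move}
\text{if $\omega$ has law $\P(\,\cdot\mid N=j)$, then $\omega^k$ has law $\P(\,\cdot\mid N=j+k)$.}
\end{equation}

\begin{prop}\label{p:shift}
For each $\eta>0$ there are $\theta>0$, $k_0$ and, for all large $r$, an event $\cG$ with $\P(\cG^c)\le e^{-\theta r^d}$, such that the following holds. If $\omega\in\cG$, then $N/n\in[\frac p2,\frac{1+p}2]$, and for $k_0\le|k|\le\theta r^d$,
\[
\sup_{B_{\theta r}}\big|r^{d-1}\big(\phi(\cdot,\omega^k)-\phi(\cdot,\omega)\big)-k\gamma\big|\le\eta|k|
\]
with probability at least $1-\eta$ over the moves.
\end{prop}

\begin{proof}
Let $U_z$ be the $1$-neighborhood of the cell $z$, and let $\sT_z$ be the form associated with a switch of this cell. Let $\Delta_z=r^{d-1}(\phi'-\phi)$ be the resulting increment.

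\emph{Step 1: the size of an increment.} Suppose that $\fint_{B_{8r}}|\phi|^2\le r^2$. By the Caccioppoli and Meyers inequalities, there is $\nu\in(0,1]$ such that for $x\in B_{r/2}$,
\begin{equation}\label{e:meyers}
\fint_{B_{4r}}|\nabla V|^{2+2\nu}+\fint_{B_{3r}\setminus B_{3r/4}}|r^{d-1}\nabla G_a(x,\cdot)|^{2+2\nu}\le C.
\end{equation}
For active $z$, the increment $\Delta_z$ is $a$-harmonic in $B_{r/2}$. By \eqref{e:infl} and local boundedness,
\[
\sup_{B_{r/4}}|\Delta_z|\le X_z:=C\|\nabla V\|_{L^2(U_z)}\fint_{B_{r/2}}\|r^{d-1}\nabla G_a(x,\cdot)\|_{L^2(U_z)}\,dx.
\]
Hence, for $\varrho\le1/8$,
\begin{equation}\label{e:X}
\frac1n\sum_{z\text{ active}}X_z^{1+\nu}\le C,\qquad\operatorname*{osc}_{B_{\varrho r}}\Delta_z\le C\varrho^\alpha X_z.
\end{equation}

\emph{Step 2: the mean increment in a typical medium.} Let $\psi$ be a smooth probability density supported in $B_\varrho$ and depending only on $x\cdot\bar a^{-1}x$. Then $\bar L^{-1}\psi=\bar G$ outside $B_\varrho$. Put $\psi_r=r^{-d}\psi(\cdot/r)$ and $g=r^{d-1}L_a^{-1}\psi_r$. By \eqref{e:infl}, $\la\psi_r,\Delta_z\ra=-\sT_z(\nabla V,\nabla g)$.

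Let $\E'$ denote the average over the resampled cell, and define
\[
\Theta_+(\omega)=-\frac1n\sum_{z\text{ active, off}}\E'\,\sT_z(\nabla V,\nabla g).
\]
Define $\Theta_-$ in the same way with the cells that are on. By \eqref{e:H1}, we may replace $\nabla g$ on $U_z$ by $\partial_k\bar G(\ell z/r)\nabla V_k$, with an error that tends to zero in probability as $r\to\infty$. The array $1_{\{z\text{ off}\}}\E'\sT_z(\nabla V_i,\nabla V_k)$ is stationary and ergodic, with mean $(1-p)\bar\Pi_{ik}$. The array for the cells that are on has mean $-p\bar\Pi_{ik}$. Therefore, in probability,
\begin{equation}\label{e:typ}
(\Theta_+,\Theta_-,N/n)\longrightarrow((1-p)\gamma,\,-p\gamma,\,p).
\end{equation}

\emph{Step 3: stability.} Given a small $\vartheta$, call a cell \emph{relevant} if $U_z$ meets $B_{r/\vartheta}$. Say that $\omega$ and $\tilde\omega$ are \emph{close} if they differ in at most $\vartheta r^d$ relevant cells and both satisfy $\fint_{B_{8r}}|\phi|^2\le\vartheta^2r^2$. We claim that the triple in \eqref{e:typ} then differs by $o(1)$ between $\omega$ and $\tilde\omega$. In this step, $o(1)$ tends to zero with $\vartheta$, uniformly for large $r$, with $\psi$ fixed.

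The claim is clear for $N/n$. For $\Theta_\pm$ we compare the three ingredients in turn. By Caccioppoli's inequality and \eqref{e:meyers},
\[
\fint_{B_{3r}}|\nabla V-\nabla\tilde V|^2\le C\fint_{B_{4r}}\big(r^{-2}|\phi-\tilde\phi|^2+|(a-\tilde a)\nabla V|^2\big)=o(1).
\]
Next, $\int|\nabla g|^{2+2\nu}\le C_\psi r^d$ and $\int_{|x|>r/\vartheta}|\nabla g|^2\le C\vartheta^{d-2}r^d$. Hence
\[
r^{-d}\int|\nabla g-\nabla\tilde g|^2\le Cr^{-d}\int|(a-\tilde a)\nabla g|^2=o(1).
\]
Finally, suppose that $\omega=\tilde\omega$ within distance $R$ of the cell $z$, and resample this cell identically in both. By the maximum principle, the function $L_{a'}^{-1}\nabla\cdot((a'-a)F)$ is bounded by $C\|F\|_{L^2(U_z)}|x-\ell z|^{2-d}$ far from the cell. Its energy in the region where $a'\ne\tilde a'$ is thus at most $CR^{2-d}\|F\|_{L^2(U_z)}^2$. It follows that $\|\sT_z-\tilde\sT_z\|\le CR^{1-d/2}$.

Take $R=\vartheta^{-1/(2d)}$. The last bound then applies to all but a fraction $C\vartheta^{1/2}$ of the active cells. The other cells contribute $o(1)$, by H\"older's inequality and the $L^{2+2\nu}$ bounds. This proves the claim.

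\emph{Step 4: the good event.} Fix a small $\eta'>0$. Choose $\vartheta$ so that the error in Step~3 is at most $\eta'$. Let $\mathcal T$ be the event that the triple in \eqref{e:typ} is within $\eta'$ of its limit and $\fint_{B_{8r}}|\phi|^2\le\vartheta^2r^2$. For large $r$, $\P(\mathcal T)\ge1/2$. Let $\cG$ be the event that
\begin{itemize}
\item $\omega$ differs from some $\tilde\omega\in\mathcal T$ in at most $\vartheta r^d/2$ relevant cells, and
\item $\fint_{B_{8r}}|\phi|^2\le\vartheta^2r^2/4$.
\end{itemize}
There are at most $C_\vartheta r^d$ relevant cells. Concentration for the Hamming distance \cite{Ta}, together with \eqref{e:crude}, gives $\P(\cG^c)\le e^{-c_\vartheta r^d}$.

Let $\omega\in\cG$ and $|k|\le\theta r^d$. By \eqref{e:pert}, Sobolev's inequality and \eqref{e:meyers},
\[
\fint_{B_{8r}}|\phi(\cdot,\omega^k)-\phi(\cdot,\omega)|^2\le C\theta^{\nu/(1+\nu)}r^2.
\]
So for small $\theta$, every configuration visited by the moves is close to $\tilde\omega$.

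At each up-move, the conditional mean of $\la\psi_r,\Delta_z\ra$ is therefore $\Theta_+n/(n-N)=\gamma+O(\eta')$. At each down-move it is $\Theta_-n/N=-\gamma+O(\eta')$. By \eqref{e:X}, the conditional moments of order $1+\nu$ are bounded. We apply Burkholder's inequality to the martingale part, and \eqref{e:X} to the oscillation. Averaging over the moves only, we get
\[
\E\sup_{B_{\varrho r}}\big|r^{d-1}(\phi(\cdot,\omega^k)-\phi(\cdot,\omega))-k\gamma\big|\le C\big(\eta'|k|+|k|^{1/(1+\nu)}+\varrho^\alpha|k|\big),
\]
where $C$ does not depend on $\varrho$, $\eta'$ or $\vartheta$. Choose $\varrho$ and $\eta'$ small, then $\vartheta$, then $\theta\le\min(\varrho,c_\vartheta)$ small, and $k_0$ large. Markov's inequality concludes the proof.
\end{proof}

\section{A ratio limit theorem}\label{s:ratio}

In this section $t\to\infty$, possibly along a sequence. We are given $\xi_t\to\xi$ with $\kappa=\kappa(\xi)>0$, and numbers
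\[
s=s_t\sim t,\qquad\beta=\beta_t\sim d\,\kappa^{-d}t^{d-1}.
\]

\begin{prop}\label{p:ratio}
Fix $R\ge0$, and let $M=\sup_{Q_{Rt}}\xi_t\cdot\phi$ and $M^-=\sup_{Q_{Rt}}(-\xi_t\cdot\phi)$. For every $y\in\R$,
\begin{equation}\label{e:ratio}
\frac{\P(M>s+y/\beta)}{\P(M>s)}\longrightarrow e^{-y}.
\end{equation}
Moreover, $\P(M>s,\,M^->s)=o\big(\P(M>s)+\P(M^->s)\big)$.
\end{prop}

\begin{proof}
Fix a small $\eta>0$. We use Section~\ref{s:switch} with $r=Kt$, where $K$ is a large constant. Set
\[
\delta=r^{1-d}\gamma\cdot\xi,\qquad\lambda_*=\lim\beta\delta=d\,\kappa^{-d}K^{1-d}\gamma\cdot\xi>0.
\]
Apply Proposition~\ref{p:shift} with a small multiple of $\eta$. Then take $K$ so large that $Q_{Rt}\subset B_{\theta r}$ and $\theta K^d>2\kappa^{-d}$. By Proposition~\ref{p:log}, $\P(\cG^c)=o(\P(M>s))$.

For $\omega\in\cG$ and $k_0\le|k|\le\theta r^d$, we have $|M(\omega^k)-M(\omega)-k\delta|\le\eta|k|\delta$ with probability at least $1-\eta$. Writing $\pi_j=\P(N=j)$, we deduce from \eqref{e:move} that
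\begin{equation}\label{e:key}
\P\big(M>s+(k-\eta|k|)\delta,\ N=j+k\big)\ge(1-\eta)\frac{\pi_{j+k}}{\pi_j}\,\P(M>s,\ N=j,\ \cG).
\end{equation}
For the values of $j$ allowed by $\cG$, and for $|k|\le cn$,
\begin{equation}\label{e:bin}
\log\frac{\pi_{j+k}}{\pi_j}=-k\lambda(j)+O\Big(\frac{k^2}n\Big),\qquad\lambda(j)=\log\frac{j(1-p)}{(n-j)p}.
\end{equation}

\emph{Step 1: many moves determine $\lambda(N)$.} We claim that
\begin{equation}\label{e:temp}
\P\big(\cG,\ |\lambda(N)-\lambda_*|\le3\eta\lambda_*\ \big|\ M>s\big)\longrightarrow1.
\end{equation}
Take $k=\pm\lfloor\tau t^d\rfloor$, where $\tau>0$ is a small constant. Let $\mathcal B$ be the set of allowed $j$ with $k\lambda(j)<(k-3\eta|k|)\lambda_*$. If $\tau$ is small enough, \eqref{e:bin} gives
\[
\pi_{j+k}/\pi_j\ge\exp\big(-(k-2\eta|k|)\lambda_*\big)\quad\text{for }j\in\mathcal B.
\]
On the other hand, Proposition~\ref{p:log} and the convexity of $x\mapsto x^d$ give
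\[
\P\big(M>s+(k-\eta|k|)\delta\big)\le\P(M>s)\exp\big(-(k-\eta|k|)\lambda_*+o(t^d)\big).
\]
Summing \eqref{e:key} over $j\in\mathcal B$, we obtain
\[
\P(M>s,\ N\in\mathcal B,\ \cG)\le\P(M>s)\exp\big(-\eta|k|\lambda_*+o(t^d)\big).
\]
The right side is $o(\P(M>s))$. Positive $k$ excludes $\lambda(N)<(1-3\eta)\lambda_*$, and negative $k$ excludes $\lambda(N)>(1+3\eta)\lambda_*$. This proves \eqref{e:temp}.

\emph{Step 2: boundedly many moves give the ratio.} Let $y\ne0$, and let $k$ be the least integer with $(k-\eta|k|)\lambda_*>y$. It does not depend on $t$. Since $\lambda_*\to0$ as $K\to\infty$, we may assume that $|k|\ge k_0$ and $k\lambda_*=y+O_y(\eta)$. Sum \eqref{e:key} over those $j$ with $|\lambda(j)-\lambda_*|\le3\eta\lambda_*$. By \eqref{e:bin} and \eqref{e:temp},
\[
\liminf\frac{\P(M>s+y/\beta)}{\P(M>s)}\ge(1-\eta)e^{-y-O_y(\eta)}.
\]
Letting $\eta\to0$ gives one half of \eqref{e:ratio}. The other half is the same bound with $(s,y)$ replaced by $(s+y/\beta,-y)$.

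\emph{Step 3: the two signs.} Recall that $\kappa(-\xi)=\kappa(\xi)$. Step~1 applies to $M^-$, with the same cells and with up- and down-moves exchanged. Thus, with conditional probability tending to one, $\lambda(N)<0$ given $M^->s$, whereas $\lambda(N)>0$ given $M>s$. The last assertion follows.
\end{proof}

Theorem~\ref{t:tail} follows from Lemma~\ref{l:kappa} and from Propositions~\ref{p:log} and~\ref{p:ratio} with $R=0$.

We now pass to absolute values and larger cubes. Let $P_L(s)=\P(\sup_{Q_L}|\xi_t\cdot\phi|>s)$.

\begin{lem}\label{l:big}
Suppose that $L/t\to\infty$, $L'/t\to\infty$ and $L,L'\le t^C$. Then for every $y\in\R$,
\[
\frac{P_L(s+y/\beta)}{P_L(s)}\longrightarrow e^{-y},\qquad\frac{P_{L'}(s)}{P_L(s)}\sim\Big(\frac{L'}L\Big)^d.
\]
\end{lem}

\begin{proof}
By Proposition~\ref{p:ratio}, $P_{Rt}(s)\sim\P(M>s)+\P(M^->s)$ for fixed $R$. So the first limit holds for $P_{Rt}$.

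We claim that there is $R_0$ with the following property. For any two cubes of side $t$ at distance at least $R_0t$, the probability that $|\xi_t\cdot\phi|$ exceeds $s$ in both is at most $\exp(-\frac32(t/\kappa)^d)$, for large $t$. Indeed, fix a small $\delta$, and choose $K$ and then $K'$ large. By \eqref{e:det} and \eqref{e:loc}, on each cube $\phi$ is within $\delta t$ of a translate of $\phi^{Kt,K't}$, except with probability $\exp(-2(t/\kappa)^d)$. The two approximations are independent if $R_0>3K'$. The claim then follows from Proposition~\ref{p:log}.

Let $R$ be a large integer. We can cover $Q_L$ by $\lceil L/(Rt)\rceil^d$ cubes of side $Rt$. We can also place in it $\lfloor L/((R+R_0)t)\rfloor^d$ such cubes at mutual distance at least $R_0t$. Use the union bound for the first family and Bonferroni's inequality for the second. There are polynomially many pair terms, so they are negligible by the claim. We find
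\[
\Big(\frac R{R+R_0}\Big)^d-o(1)\le\frac{P_L(s)/L^d}{P_{Rt}(s)/(Rt)^d}\le1+o(1).
\]
The same holds for $L'$, and with $s+y/\beta$ in place of $s$. Letting $R\to\infty$ gives both assertions.
\end{proof}

\section{An analysis of the maximum}\label{s:max}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\Xi=\nabla u(T,\cdot)$, which is a Schwartz function. Tile $\R^d$ by cubes $Q$ of side $L$, a power of $|\log\eps|$ specified below. Let $\xi_Q$ be the value of $\Xi(\eps\,\cdot)$ at the center of $Q$, and let $M_Q=\sup_Q|\xi_Q\cdot\phi|$. By \eqref{e:crude}, $\sup_x|\phi(x)|/\la\eps x\ra\le|\log\eps|$ with probability tending to one. With Proposition~\ref{p:unif}, this shows that for some $c>0$,
\begin{equation}\label{e:reduce}
\P\big(\big|\eps^{-1}\mathcal E_\eps-\sup\nolimits_QM_Q\big|>\eps^c\big)\longrightarrow0.
\end{equation}

\emph{Step 1: a union bound.} If $0\le\kappa_1<\kappa_2$, then
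\begin{equation}\label{e:union}
\sum_{Q\,:\,\kappa(\xi_Q)\le\kappa_1}\P\big(M_Q>\kappa_2(d|\log\eps|)^{1/d}\big)\longrightarrow0.
\end{equation}
For the cubes outside $B_{R/\eps}$, with $R$ large, this follows from \eqref{e:crude} and the decay of $\Xi$. There are at most $C\eps^{-d}$ other cubes. By Proposition~\ref{p:log} and a covering, each contributes at most $\eps^{d+c}$. This bound is uniform in $Q$, because the proposition allows arbitrary convergent sequences $\xi_t$.

If the medium is degenerate, then $\kappa=0$, and \eqref{e:reduce} and \eqref{e:union} finish the proof. Assume now that it is not. Then the kernel of $\kappa$ is a proper subspace. The gradient of a nonzero decaying function cannot stay in such a subspace, so $\kappa_*>0$. Set
\[
t=\kappa_*(d|\log\eps|)^{1/d},\qquad\beta=d\,\kappa_*^{-d}t^{d-1}=d^2|\log\eps|/t,\qquad L=t^{14d}.
\]

\emph{Step 2: the centering.} For small $\eta>0$, let $\cQ$ be the family of cubes with $\kappa(\xi_Q)>(1-2\eta)\kappa_*$, and let $\Sigma(s)=\sum_{Q\in\cQ}\P(M_Q>s)$. Then
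\begin{equation}\label{e:three}
\sum_{Q\notin\cQ}\P(M_Q>(1-\eta)t)\to0,\qquad\Sigma((1+\eta)t)\to0,\qquad\Sigma((1-\tfrac\eta2)t)\to\infty.
\end{equation}
The first two limits are cases of \eqref{e:union}. For the third, at least $c(\eps L)^{-d}$ cubes satisfy $\kappa(\xi_Q)\ge(1-\frac\eta4)\kappa_*$. By Proposition~\ref{p:log}, each of them contributes at least $\eps^{d-c}$.

By a diagonal argument, \eqref{e:three} remains true for some $\eta=\eta_\eps\to0$ with $\eta_\eps\ge1/t$. We make this choice and define
\[
m_\eps=\inf\{s:\Sigma(s)\le1\}.
\]
For small $\eps$ we have $(1-\frac\eta2)t\le m_\eps\le(1+\eta)t$. In particular, $m_\eps\sim t$.

Every limit point $\xi$ of vectors $\xi_Q$ with $Q\in\cQ$ satisfies $\kappa(\xi)=\kappa_*$. By compactness, Lemma~\ref{l:big} thus holds uniformly over $Q\in\cQ$, with the same $\beta$. Hence $\Sigma(m_\eps+y/\beta)/\Sigma(m_\eps)\to e^{-y}$. For $y>0$ we have $\Sigma(m_\eps+y/\beta)\le1\le\Sigma(m_\eps-y/\beta)$, so $\Sigma(m_\eps)\to1$. Therefore
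\begin{equation}\label{e:int}
\Sigma(m_\eps+y/\beta)\longrightarrow e^{-y}\quad\text{for all }y\in\R.
\end{equation}

\emph{Step 3: independence.} Replace each $Q\in\cQ$ by the concentric cube $Q^-$ of side $L-t^{13d}$. By the second part of Lemma~\ref{l:big}, the expected number of cubes for which this removes an exceedance of $m_\eps+y/\beta$ tends to zero.

Cover each $Q^-$ by unit cubes. On each of them, replace $\phi$ by the corresponding translate of $\phi^{r,r^3}$, with $r=t^{4d}$. Let $\tilde M_Q$ be the resulting supremum over $Q^-$. These variables are independent, since $r^3\ll t^{13d}$. By \eqref{e:det} and \eqref{e:loc}, the replacement changes every supremum by at most $Ct^{-d}=o(1/\beta)$, outside an event of probability $C\eps^{-d}\exp(-ct^{2d})$. This probability is smaller than any power of $\eps$.

It follows from \eqref{e:int} that $\sum_{Q\in\cQ}\P(\tilde M_Q>m_\eps+y/\beta)\to e^{-y}$. The terms of this sum tend to zero uniformly. By independence and the first limit in \eqref{e:three},
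\[
\P\big(\sup\nolimits_QM_Q\le m_\eps+y/\beta\big)\longrightarrow\exp(-e^{-y}).
\]
Since $\beta m_\eps\sim d^2|\log\eps|$, this and \eqref{e:reduce} give \eqref{e:main}.
\end{proof}

\section{The elliptic equation}\label{s:ell}

\begin{proof}[Proof of Theorem~\ref{t:ell}]
Section~\ref{s:max} used only two facts about the equation: that $u(T,\cdot)$ is a nonzero Schwartz function, and Proposition~\ref{p:unif}. The first also holds for $U$. For the second, \eqref{e:2s} shows that $w=U_\eps-U-\eps\phi_i^\eps\partial_iU$ solves
\[
(1+L_\eps)w=\eps\nabla\cdot(\Gamma_i^\eps\nabla\partial_iU)-\eps\phi_i^\eps\partial_iU.
\]
The energy estimate with the weight $\la cx\ra$, $c$ small, and the interior H\"older estimate give the analogues of \eqref{e:en} and \eqref{e:net}. With $v_\eps=(1+L_\eps)^{-1}g$, we have
\[
\la g,w\ra=-\eps\int\big(\nabla v_\eps\cdot\Gamma_i^\eps\nabla\partial_iU+v_\eps\phi_i^\eps\partial_iU\big),
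\]
and its mean is $O(\eps^2)$ by \eqref{e:cancel}. Resampling $\omega_z$ changes $\la g,U_\eps\ra$ by at most $\Lambda\int_{O_z}|\nabla v_\eps||\nabla U'_\eps|$. So the variance bounds of Section~\ref{s:rem} hold with the time integrals removed. Hence $\E\|w\|_{L^\infty}\le C\eps^{1+\alpha_0}$, as required.
\end{proof}

\end{document}
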